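# The phase transition of Φ⁴₃: sharpness, continuity, and ergodicity up to and at the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dynamic $\Phi^4_3$ model on $\mathbb R^3$ has a unique invariant measure if and only if its mass parameter is at least the critical value. The critical point is included, and above it convergence is exponential, uniformly in the initial condition. We also prove that the phase transition of the continuum $\Phi^4_3$ theory is sharp and continuous, with a power-law bound on the critical magnetisation. The static and dynamic results are linked by an entropy bound, which we derive from the space-time localisation estimate of Moinat and Weber.

## 1. Introduction

Consider the renormalised equation
$$(\partial_t-\Delta)u=-u^3-(\mu-\infty)u+\sqrt2\,\xi ,\tag{1.1}$$
where $\xi$ is space-time white noise on $\mathbb R\times\mathbb R^3$ and $\mu\in\mathbb R$. Any positive coupling constant reduces to $1$ by a dilation.

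On the torus of side $L\in\mathbb N$ the equation has a unique invariant measure $\nu^L=\nu^L_\mu$, the periodic $\Phi^4_3$ measure. Write $X(\phi)=\int\phi$ and
$$\chi^L(\mu)=\frac{\nu^L(X^2)}{L^3},\qquad M^L(\mu,h)=\frac{\nu^L(Xe^{hX})}{L^3\,\nu^L(e^{hX})}.$$
Let $\chi$ and $M$ be their upper limits as $L\to\infty$. The critical point and the spontaneous magnetisation are
$$\mu_c=\inf\{\mu:\chi(\mu)<\infty\},\qquad m^*(\mu)=\lim_{h\downarrow0}M(\mu,h).$$
It is known that $\mu_c$ is finite [BFS83, FSS]; see [BD, §1].

### Previous results

Moinat and Weber [MW] bounded solutions of (1.1) locally, independently of all boundary conditions. Their stated aim was the study of large scales and of invariant measures on the whole space. The best results on these questions are the following.

- Duch, Hairer, Yi and Zhao [DHYZ] constructed the Markov process on $\mathbb R^3$. They proved uniqueness of its invariant measure at small coupling, that is, for $\mu\gg\mu_c$, and left the rest of the high temperature phase open.
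- Bauerschmidt, Dagallier and Weber [BDW] proved uniqueness for $\mu>\mu_c$ in dimension two. They identify an entropy bound as the obstacle in dimension three. They also note that sharpness, meaning the existence of magnetised states for every $\mu<\mu_c$, is open in the continuum.
- The measure was constructed at weak coupling in [FO76], and at strong coupling by correlation inequalities in [FO77]. McBryan and Rosen [MR] studied the approach to the critical point from the single-phase side.
- On a fixed lattice, sharpness is due to [ABF]. Continuity in dimension three is due to [ADS] for the Ising model and to [GPPS] for the $\varphi^4$ model. A recent preprint [P] proves polynomial one-arm decay for the critical Ising model on $\mathbb Z^3$. These theorems do not address the continuum limit, which requires estimates uniform in the lattice spacing.

### New results

**Theorem 1.** There are constants $c,C>0$ such that:

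(a) $(\mu-\mu_c)^{-1}\le\chi(\mu)\le C(\mu-\mu_c)^{-2}$ for $0<\mu-\mu_c\le1$;

(b) $m^*(\mu)\ge c(\mu_c-\mu)^{1/2}$ for $\mu<\mu_c$;

(c) $M(\mu,h)\le C\big(h+(\mu_c-\mu)_+\big)^{1/281}$ if $h>0$ and $h+(\mu_c-\mu)_+\le c$.

In particular $m^*(\mu_c)=0$, and $m^*$ is Hölder continuous at $\mu_c$.

Let $u^\phi_t$ denote the solution of (1.1) on $\mathbb R^3$ started from $\phi$. It takes values in the weighted Besov space $E$ of [DHYZ].

**Theorem 2.** Equation (1.1) has a unique invariant probability measure on $E$ if and only if $\mu\ge\mu_c$. More precisely:

(a) If $\mu\ge\mu_c$ and $f\in C_c^\infty(\mathbb R^3)$, then solutions driven by the same noise satisfy
$$\sup_{\phi,\phi'\in E}\mathbb E\,\big|u_t^\phi(f)-u_t^{\phi'}(f)\big|\to0\qquad(t\to\infty).$$
The convergence is exponentially fast if $\mu>\mu_c$.

(b) If $\mu<\mu_c$, there are two translation-invariant invariant measures with means $\pm m$, where $m\ge c(\mu_c-\mu)^{1/2}$.

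**Corollary 3.** For $\mu\ge\mu_c$, the measures $\nu^L$ converge to the unique invariant measure $\nu$. It is Euclidean invariant, reflection positive and mixing under translations, and
$$\log\nu(e^{\phi(f)})\le\tfrac12\big(|f|,(-\Delta)^{-1}|f|\big).$$

The exponent $1/281$ is far from the predicted value of about $0.21$. We do not classify the invariant measures for $\mu<\mu_c$.

### Outline

Parts (a) and (b) of Theorem 1 follow from classical inequalities, by the argument of [A85] written in continuum units (Section 3). The main work is in Theorem 1(c) and Theorem 2.

For Theorem 1(c), we write $M/h$ as a sum over random walks. An external field raises the energy density $\langle\phi^2\rangle$ by an amount $D$, and we show that $D$ is at least a power of $M$. The field then penalises each walk exponentially in its capacity. This suppresses long walks and bounds $M/h$ (Sections 4 and 5).

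For Theorem 2, we use [MW] to show that a short, strong forcing pushes a solution above all unforced solutions, at an entropy cost proportional to the volume (Section 6). Theorem 1(c) then shows that the forced solution relaxes (Section 7).

## 2. Setting and quoted results

### 2.1 The lattice model

Let $\varepsilon=2^{-n}$ and $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^3$. Integrals, norms, convolutions and the pairing $(f,g)$ refer to $\varepsilon^3$ times counting measure. For $V,h:\Lambda\to\mathbb R$, let $\langle\cdot\rangle_{V,h}$ have density
$$\frac1{\mathcal Z(V,h)}\exp\Big(-\int\Big[\tfrac12|\nabla\phi|^2+\tfrac14\phi^4+\tfrac12(\mu+a_\varepsilon+V)\phi^2-h\phi\Big]\Big).$$
Here $a_\varepsilon$ is the usual counterterm, chosen independently of $L$ and $\mu$. A semicolon denotes a cumulant. For a constant $h>0$ put
$$G_V(x,y)=\langle\phi_x\phi_y\rangle_{V,0},\qquad m_V(x)=\langle\phi_x\rangle_{V,h},$$
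$$D_V(x,y)=\langle\phi_x\phi_y\rangle_{V,h}-\langle\phi_x\phi_y\rangle_{V,0}.$$
We omit $V$ when it vanishes, and write translation-invariant kernels as functions of one variable. In lattice computations $\chi=\int G$ and $M=\langle\phi_0\rangle_{0,h}$.

**Eventually** means: for all large $L$, and then all small $\varepsilon$. These thresholds may depend on every parameter that has been fixed. Constants $c,C$ never depend on $\varepsilon$ or $L$.

**The Simon–Griffiths approximation** [SG]. Place a block of $N$ Ising spins at each $v\in\Lambda$. Define $\alpha$ by $N\alpha^4=3\varepsilon^3$, and let $\phi_v$ be the sum of the spins in the block divided by $N\alpha$. Give configurations the weight
$$\exp\Big(\tfrac12N\alpha^2\sum_v\phi_v^2-\int\Big[\tfrac12|\nabla\phi|^2+\tfrac12(\mu+a_\varepsilon)\phi^2-h\phi\Big]\Big).$$
For large $N$ this is an Ising ferromagnet. Its couplings are $(1+o(1))/N$ within blocks and $O(N^{-3/2})$ between blocks.

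As $N\to\infty$, the law of $\phi$ converges to $\langle\cdot\rangle_{0,h}$ with all moments. A correlation of $n$ distinct spins, divided by $\alpha^n$, converges to the corresponding field correlation.

If $k_v$ spins are deleted from block $v$, and $\alpha^2\varepsilon^{-3}k_v\to V(v)$, then the limit is $\langle\cdot\rangle_{V,h}$ instead. Indeed, by Stirling's formula the a priori weight of $\phi_v$ is proportional to
$$\exp\Big(-\frac{N^2\alpha^2\phi_v^2}{2(N-k_v)}-\frac{N\alpha^4\phi_v^4}{12}+o(1)\Big),$$
and $N^2\alpha^2/(N-k_v)=N\alpha^2+\varepsilon^3V(v)+o(1)$.

We use the following known facts.

**(C1) Classical inequalities** [FFS]. The FKG inequality holds for every $h$. For $h\ge0$:

- Monomials have nonnegative means and covariances (Griffiths). Hence moments increase with $h$ and decrease with $V$.
- $\langle\phi_x;\phi_y;\phi_z\rangle\le0$ (GHS).
- $\langle\phi_w\phi_x\phi_y\phi_z\rangle$ is at most the sum, over the three pairings, of the products of second moments (Lebowitz).

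**(C2) Ding–Song–Sun** [DSS, Theorem 1.1 and its stated extension to $\phi^4$]. For any field $g$ and any $H\ge0$,
$$\langle\phi_x\rangle_{V,g+H}-\langle\phi_x\rangle_{V,g-H}\le2\langle\phi_x\rangle_{V,H},\qquad 0\le\langle\phi_x;\phi_y\rangle_{V,g}\le G_V(x,y).$$
Consequently, in any field, $X$ is sub-Gaussian about its mean with variance parameter $\chi L^3$.

**(C3) Infrared bound** [FSS]. For $k\ne0$, $\hat G(k)$ lies between $0$ and the inverse symbol of the lattice operator $-\Delta$. In particular $\hat G(k)\le C|k|^{-2}$.

**(C4) Aizenman–Graham** [AG]. In a finite zero-field Ising ferromagnet with couplings $J$,
$$-\langle\sigma_w;\sigma_x;\sigma_y;\sigma_z\rangle\le2\sum_{u,v}J_{uv}\langle\sigma_w\sigma_x;\sigma_u\sigma_v\rangle\langle\sigma_v\sigma_y\rangle\langle\sigma_v\sigma_z\rangle+2\langle\sigma_w\sigma_x\rangle\sum_{v\in\{w,x\}}\langle\sigma_v\sigma_y\rangle\langle\sigma_v\sigma_z\rangle .$$

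**(C5) Large mass** [BD, Proposition 4.1, together with Griffiths' inequality]. Let $\mathsf C_s$ be the kernel of $(-\Delta+1+s)^{-1}$. There are arbitrarily large constants $s$ such that
$$s\,\|(G_s-\mathsf C_s)_+\|_1\le\tfrac1{10}$$
for all $\mu\ge\mu_c$, all $\varepsilon$ and all large $L$.

**(C6) Log-Sobolev inequality** [BD, Theorem 1.1]. For $\mu>\mu_c$ there is $\gamma>0$ such that, eventually, in every external field,
$$\operatorname{Ent}(\psi^2)\le\frac2\gamma\,\big\langle\|\delta\psi/\delta\phi\|_2^2\big\rangle .$$
The theorem in [BD] is stated at zero field. Its proof bounds the Hessian of the renormalised potential by applying (C2) to a covariance in an arbitrary field. An external field only shifts that field, so the proof and the constant are unchanged.

### 2.2 The equation

**(S1) Torus.** The solutions with mollified noise converge in probability, globally in time [H, MW]. The limit is a Markov flow whose semigroup $P^L_t$ has a unique invariant measure $\nu^L$ [HMt, HS].

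The stationary lattice Langevin dynamics converges in law to the stationary solution. This combines [HMa, Theorem 1.1] with the uniqueness just quoted and tightness of the lattice measures, which follows from [GH], (C2) and (C3). By (C2), the lattice quantities $\chi$ and $M$ converge to $\chi^L$ and $M^L$.

**(S2) Whole space** [DHYZ, Theorem 1.1 and §2.1]. For every $\mu$, equation (1.1) defines a Euclidean covariant Feller semigroup $P_t$ on $E$. If periodic initial data converge to $\phi$ in $E$, then the torus solutions driven by the periodised noise converge in probability to $u^\phi_t$. The laws of the torus solutions at time $1$ are tight in $E$ and have bounded moments, uniformly in $L$ and in the initial data.

The estimate of [MW] is stated in Section 6.

## 3. Sharpness

Since $\hat G\le\chi$, Plancherel's identity and (C3) give
$$\|G\|_2^2\le\chi^2/L^3+C\chi^{1/2}.\tag{3.1}$$

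Apply (C4) to four distinct spins of the Simon–Griffiths model, divide by $\alpha^4$, and let $N\to\infty$. Only pairs $u,v$ in a common block survive. Since $N\alpha^4=3\varepsilon^3$, we get
$$0\le-\langle\phi_w;\phi_x;\phi_y;\phi_z\rangle\le6\int\langle\phi_w\phi_x;\phi_v^2\rangle\, G(v-y)G(v-z)\,dv .$$
Moreover
$$-\chi'(\mu)=\tfrac12\iint\langle\phi_w\phi_x;\phi_0^2\rangle\,dw\,dx=\chi^2+\tfrac12\iint\langle\phi_w;\phi_x;\phi_0;\phi_0\rangle\,dw\,dx .$$
Therefore
$$\frac{\chi^2}{1+6\|G\|_2^2}\le-\chi'\le\chi^2 .$$
The upper bound says that $1/\chi$ is $1$-Lipschitz. This gives the lower bound in Theorem 1(a).

The lower bound and (3.1) give $1\le-\chi'\,(\chi^{-2}+C\chi^{-3/2}+CL^{-3})$. Integrating over $[\mu,\mu+s]$,
$$s\le\chi(\mu+s)^{-1}+C\chi(\mu+s)^{-1/2}+C\chi(\mu)/L^3 .\tag{3.2}$$
If $\mu>\mu_c$, the last term tends to zero. So for $0<s\le1$, eventually
$$\chi(\mu+s)\le Cs^{-2},\tag{3.3}$$
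with $C$ independent of $\mu$. This completes the proof of (a).

If $\mu<\mu_c$, take $s<\mu_c-\mu$ and a sequence along which $\chi^L(\mu+s)\to\infty$. Then (3.2) gives
$$\limsup_L\chi^L(\mu)/L^3\ge c(\mu_c-\mu).\tag{3.4}$$
By symmetry and the convexity of $y\mapsto\cosh\sqrt y$,
$$\nu^L(e^{hX})\ge\cosh\big(h\sqrt{L^3\chi^L}\big).\tag{3.5}$$
Convexity also gives $hL^3M^L\ge\log\nu^L(e^{hX})$. Hence, for every $\mu$,
$$m^*(\mu)^2\ge\limsup_L\chi^L(\mu)/L^3.\tag{3.6}$$
Together with (3.4), this proves (b).

## 4. Two representations

### 4.1 Comparing positive field with zero field

Although $\langle\phi_x^2\rangle$ diverges as $\varepsilon\to0$, the difference $D(x,x)$ does not. The next lemma controls this difference with no divergent terms.

**Lemma 4.** Let $h>0$. There is a random function $K:\Lambda\to[0,\infty)$ such that, for all $y,v$,
$$D(y)=M\,\mathbb E[m_K(y)],\qquad M\,\mathbb E[K(v)m_K(y)]\le3G(v)D(y-v).\tag{4.1}$$
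In particular $0\le D\le M^2$. Moreover, for every $V\ge0$,
$$D_V(x,x)\ge D(0)-2M^2(G*V)(x).\tag{4.2}$$

*Proof.* First consider an Ising ferromagnet on a finite set $S$, with a positive field represented by a ghost vertex. We use the same letters $G,m,D$. A subscript $A\subset S$ now means that the spins in $A$ are deleted, and correlations involving deleted spins are zero.

Consider pairs of random currents $(n,n')$, where $n$ belongs to the model with field and $n'$ to the model without. Sources and connections refer to $S$ only, so paths may not pass through the ghost. The switching lemma [ADS, Lemma 2.2] states that the following two sets of pairs have equal weight:
$$\{\partial n=B\,\triangle\,\{x,y\},\ \partial n'=\{x,y\}\},\qquad\{\partial n=B,\ \partial n'=\emptyset,\ x\leftrightarrow y\text{ in }n+n'\}.$$
Thus $D(x,y)$ is the normalised weight of pairs with $\partial n=\{x,y\}$, $\partial n'=\emptyset$ and $x\not\leftrightarrow y$.

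For $A\ni x$, let $w_x(A)$ be the weight of pairs on $A$ and the ghost that connect $A$ and have $\partial n=\{x\}$, $\partial n'=\emptyset$. Let $q(A)$ be the weight of sourceless pairs on $S\setminus A$, divided by that on $S$. Decomposing over the clusters of $x$ and $y$ gives
$$D(x,y)=\sum_{A\cap A'=\emptyset}w_x(A)w_y(A')\,q(A\cup A')=\sum_Aw_x(A)\,q(A)\,m_A(y).\tag{4.3}$$
Also $\sum_Aw_x(A)q(A)=m(x)$, and switching gives
$$\sum_{A\ni v}w_x(A)\,q(A)=G(x,v)\,m(v).\tag{4.4}$$
Fix $A'$ in (4.3), apply (4.4) in $S\setminus A'$, and use $G_{A'}\le G$. This yields
$$\sum_{A\ni v}w_x(A)\,q(A)\,m_A(y)\le G(x,v)D(v,y).\tag{4.5}$$

Griffiths' inequality implies $q(A\cup B)\ge q(A)q(B)$. Write (4.3) in $S\setminus B$, with $x,y\notin B$. It follows that $D_B(x,y)$ is at least the part of the double sum in (4.3) in which $A\cup A'$ avoids $B$. By (4.5),
$$D_B(x,y)\ge D(x,y)-\sum_{v\in B}\big[G(x,v)D(v,y)+G(y,v)D(v,x)\big].\tag{4.6}$$

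Now take the Simon–Griffiths model and a spin $x$ in block $0$. Sample $A$ with probability $w_x(A)q(A)/m(x)$, and put
$$K^N(v)=\alpha^2\varepsilon^{-3}\,|A\cap\text{block }v|.$$
By (4.4), $\mathbb EK^N(v)\to3G(v)$. Hence $K^N$ has a subsequential limit in law, which we call $K$.

Average (4.3) and (4.5) over the spins $y$ in a block, and sum (4.5) over the spins $v$ in a block. Dividing by the appropriate powers of $\alpha$ gives (4.1) in the limit, by bounded convergence and Fatou's lemma respectively. Since $m_K\le M$, we get $D\le M^2$.

Finally, in (4.6) let $x,y$ be distinct spins in one block, and let $B$ contain $\lfloor V(v)\varepsilon^3\alpha^{-2}\rfloor$ spins of each block $v$. In the limit,
$$D_V(x,x)\ge D(0)-2\int V(v)G(x-v)D(x-v)\,dv .$$
This implies (4.2). ∎

### 4.2 Random walks

Let $\mathsf P_x$ be the law of the continuous-time walk on $\Lambda$ with generator $\Delta$. For a path $\omega$ of duration $|\omega|$, define its local time $\ell$ by $(\ell,f)=\int_0^{|\omega|}f(\omega_t)\,dt$. Put
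$$\varrho_{V,h}(\omega)=\exp\Big(-\int\big[\ell^2+(\mu+a_\varepsilon+V)\ell\big]\Big)\frac{\mathcal Z(V+2\ell,h)}{\mathcal Z(V,h)} .$$
Define a measure on paths of arbitrary duration by
$$\mathsf R^x_{V,h}[\Phi]=\int_0^\infty\mathsf E_x\big[(\varrho_{V,h}\Phi)(\omega|_{[0,t]})\big]\,dt .$$

The integration by parts formula of Brydges, Fröhlich and Spencer [BFS82] gives two identities. First, the endpoint has density $G_V(x,\cdot)$ under $\mathsf R^x_{V,0}$. Second,
$$m_V(x)=h\,\mathsf R^x_{V,h}[1].$$

We need three properties of the weights, for $h\ge0$.

**(W1)** If $\omega$ is the concatenation of $\omega_1$ and $\omega_2$, in either order, then
$$\varrho_{V,h}(\omega)=\varrho_{V,h}(\omega_1)\,\varrho_{V+2\ell_1,h}(\omega_2).$$
This follows from the definition.

**(W2)** If $W\ge0$, then $\varrho_{V+W,h}\ge e^{-(W,\ell)}\varrho_{V,h}$. Indeed, all second derivatives of $\log\mathcal Z$ in $V$ are nonnegative, by Griffiths' inequality.

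**(W3)** With $F(V)=\log\big(\mathcal Z(V,h)/\mathcal Z(V,0)\big)$,
$$\varrho_{V,h}=e^{-[F(V)-F(V+2\ell)]}\varrho_{V,0}\le\varrho_{V,0}.$$
The inequality holds because $\delta F/\delta V(x)=-\frac12D_V(x,x)\le0$.

In particular, for $V\ge0$ and a constant $s\ge0$:
$$\text{the endpoint density of }e^{-s|\omega|}\,\mathsf R^x_{V,h}\text{ is at most }G_s(x,\cdot).\tag{4.7}$$

## 5. Continuity of the transition

**Proposition 5.** There is $c>0$ such that, for every $\mu>\mu_c$ and $m\in(0,1]$, eventually
$$M(\mu,h)\ge m\quad\Longrightarrow\quad h\ge c\,m^{281}.$$

*Proof.* All constants in this proof are independent of $\mu$ and $m$. By lowering $h$, we may assume $M=m$. We may also assume $h\le m$.

We start with two preliminary estimates. For each $\eta>0$ there is, eventually, an even function $f_\eta\ge0$ with
$$G\le C\eta+f_\eta,\qquad\|f_\eta\|_2^2+\|G*f_\eta\|_\infty\le C/\eta.\tag{5.1}$$
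To see this, split $G=G_<+G_>$ at frequency $\eta$. By (C3), eventually $|G_<|\le\chi/L^3+C\eta\le C_0\eta$, and $\|G_>\|_2^2\le C/\eta$. Take $f_\eta=G\mathbf 1_{G>2C_0\eta}$. Then $f_\eta\le2|G_>|$, and
$$G*f_\eta\le2C_0\eta\|f_\eta\|_1+\|f_\eta\|_2^2\le2\|f_\eta\|_2^2 .$$

Next let $\mathcal N(t)=\mathsf E_0[\varrho_{0,h}(\omega|_{[0,t]})]$. By (W1) and $m_V\le m$,
$$\int_0^\infty\mathcal N=\frac mh,\qquad\int_t^\infty\mathcal N\le\mathcal N(t)\,\frac mh.\tag{5.2}$$

**Step 1: a Harnack inequality for $D$.** Take $s\ge1$ as in (C5). Then $\|G_s\|_1\le2/s$. By (3.1) at $\mu+s$ and (5.1) with $\eta=1$, we have $(G_s,G)\le Cs^{-1/4}$. Fix $s$ so large that $(G_s,G)\le\frac1{10}$.

Let $\Gamma$ be the endpoint density of $e^{-s|\omega|}\mathsf R^0_{0,h}$. We claim that
$$s\,(\Gamma,D)\le2D(0).\tag{5.3}$$

Let $\Gamma(y;v)$ be the same density with an extra factor $\ell(v)$. Split the path at the visit to $v$. By (W1), used in either order, and (4.7),
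$$\Gamma(y;v)\le\min\big\{G_s(v)\Gamma(y-v),\ \Gamma(v)G_s(y-v)\big\}.\tag{5.4}$$
Similarly, for any $K\ge0$,
$$h\,\mathsf R^y_{K,h}[\ell(v)]\le G(y-v)\,m_K(v).$$

In the formula $m_K(0)=h\,\mathsf R^0_{K,h}[1]$, insert $1\ge\int_0^{|\omega|}se^{-st}dt$. Split the path at time $t$ into an initial piece $\omega_1$ and a final piece $\omega_2$. By (W1) and (W2),
$$\varrho_{K,h}(\omega)\ge\varrho_{0,h}(\omega_1)\,\varrho_{K,h}(\omega_2)\,\big(1-(K+2\ell_2,\ell_1)\big).$$
Integrating over both pieces gives
$$m_K(0)\ge s(\Gamma,m_K)-s\iint\Gamma(y;v)\big[K(v)m_K(y)+2G(y-v)m_K(v)\big]\,dy\,dv .$$
Take $K$ from Lemma 4, multiply by $m$, and take expectations:
$$D(0)\ge s(\Gamma,D)-s\iint\Gamma(y;v)\big[3G(v)D(y-v)+2G(y-v)D(v)\big]\,dy\,dv .$$
Use the first bound in (5.4) for the first term in brackets, and the second bound for the second term. The double integral is then at most $5(G_s,G)(\Gamma,D)$. This proves (5.3).

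We next locate the mass of $s\Gamma$. By (5.2),
$$\frac mh=\int_0^\infty e^{-st}\Big(\mathcal N(t)+s\int_t^\infty\mathcal N\Big)dt\le\Big(1+\frac{sm}h\Big)\int\Gamma .$$
Since $h\le m$, it follows that $s\int\Gamma\ge\frac12$.

Choose constants $0<r_0<r_1$ such that, eventually, $s\mathsf C_s$ has mass at most $\frac1{10}$ outside the annulus $\{r_0\le|z|\le r_1\}$. Since $\Gamma\le G_s$, (C5) shows that $s\Gamma$ gives this annulus mass at least $\frac3{10}$.

We also have $(\Gamma,G)\le\frac1{10}$. Markov's inequality and (5.3) therefore give a point $z$ with
$$r_0\le|z|\le r_1,\qquad D(z)\le CD(0),\qquad G(z)\le C.\tag{5.5}$$
Finally, since $\Gamma\le G$, the ball $Q=\{|x|\le r_1\}$ satisfies
$$\int_QG\ge c.\tag{5.6}$$

**Step 2: $D(0)\ge cm^{20}$.** We use a version, uniform in $\varepsilon$, of an inequality of Lebowitz [L].

Let $\phi$ and $\phi'$ be independent samples with fields $h$ and $0$. Let $\zeta$ be an independent white noise on $\Lambda$. Put
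$$\Theta=\phi\phi'+\zeta/\sqrt3,\qquad\phi^\pm=(\phi\pm\phi')/\sqrt2 .$$
Conditioning on $\Theta$ multiplies the density by $\exp\big(-\frac32\int(\Theta-\phi\phi')^2\big)$. We have
$$\phi^4+6\phi^2\phi'^2+\phi'^4=2(\phi^+)^4+2(\phi^-)^4,\qquad2\phi\phi'=(\phi^+)^2-(\phi^-)^2 .$$
So, given $\Theta$, the fields $\phi^+$ and $\phi^-$ are independent ferromagnets in the field $h/\sqrt2$. Their conditional means are therefore nonnegative.

Define
$$U=\phi_0\phi_z-\phi_0'\phi_z'=\phi^-_0\phi^+_z+\phi^+_0\phi^-_z,\qquad U'=\phi_0\phi_z'-\phi_0'\phi_z=\phi^-_0\phi^+_z-\phi^+_0\phi^-_z .$$
Then $|\mathbb E[U'\mid\Theta]|\le\mathbb E[U\mid\Theta]$ and $\mathbb EU=D(z)$. By Cauchy–Schwarz, for every $f$,
$$\big|\mathbb E[(\Theta,f)U']\big|^2\le D(z)\,\mathbb E[(\Theta,f)^2U].\tag{5.7}$$

Let $Q'$ be a translate of $Q$, and let $|f|\le\mathbf 1_{Q'}$. Write $G^h=G+D$ and $\bar G=G+1$, so that $m^2\le G^h\le\bar G$. The Lebowitz inequality in (C1) gives
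$$\mathbb E[(\Theta,f)^2U]\le C+C\iint_{Q'\times Q'}\bar G(x-y)\big[\bar G(x-y)\bar G(z)+\bar G(x)\bar G(y-z)\big]\,dx\,dy\le C .$$
The last step uses (5.5) and the uniform local $L^2$ bound on $G$ from (5.1).

Put $r=G/G^h$. Then
$$\mathbb E[\Theta_xU']=G^h(x)\,G^h(x-z)\,\big(r(x-z)-r(x)\big).$$
Choose $f$ to be the sign of this expression on $Q'$. By (5.5) and (5.7),
$$\int_{Q'}|r(x)-r(x-z)|\,dx\le Cm^{-4}D(0)^{1/2}.\tag{5.8}$$

Cauchy–Schwarz and (5.6) give
$$\int_Qr\ge\Big(\int_QG\Big)^2\Big/\int_QG\bar G\ge c_1>0 .$$
On the other hand, for a fixed integer $R$ and large $L$, the balls $Q+nz$ with $1\le n\le R$ have bounded overlap. By (5.1) with $\eta=R^{-1/3}$,
$$\frac1R\sum_{n=1}^R\int_{Q+nz}r\le Cm^{-2}\big(\eta+(\eta R)^{-1/2}\big)\le Cm^{-2}R^{-1/3}.$$
Take $R$ to be a large constant times $m^{-6}$, so that this is at most $c_1/2$. Telescoping (5.8) gives $c_1/2\le CRm^{-4}D(0)^{1/2}$. This proves Step 2.

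**Step 3: long walks are suppressed.** Let $T=C_1m^{-140}$ with $C_1$ large. We show that
$$\int_T^{2T}\mathcal N\le C_2,\qquad\text{with }C_2\text{ independent of }C_1.\tag{5.9}$$

Let $\mathsf R'=\mathsf R^0_{1/T,0}$. By (W2) and (W3), $\mathsf R^0_{0,h}\le\mathsf R^0_{0,0}\le e^2\mathsf R'$ on the set $\{|\omega|\le2T\}$. By (3.3), $\mathsf R'$ has total mass at most $CT^2$.

Call a path with $T\le|\omega|\le2T$ *good* if $(\ell,G*\ell)\le T^{5/3}$, and *bad* otherwise.

*Good paths.* The function $F$ is decreasing. So for $0\le\theta\le2$, (4.2) gives
$$F(0)-F(2\ell)\ge\frac12\int_0^\theta\!\!\int\ell(x)D_{u\ell}(x,x)\,dx\,du\ge\frac\theta2D(0)|\omega|-\frac{\theta^2}2(\ell,G*\ell).$$
For a good path take $\theta=\frac12D(0)T^{-2/3}$. The right side is then at least $\frac18D(0)^2T^{1/3}$. By Step 2 and $m^{40}\ge T^{-2/7}$, this is at least $cT^{1/21}$. By (W3), good paths contribute at most $CT^2e^{-cT^{1/21}}\le C$ to (5.9).

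*Bad paths.* Take $f=f_\eta$ with $\eta=T^{-1/2}$, and set
$$I_t=\int_t^{|\omega|}f(\omega_u-\omega_t)\,du .$$
By (5.1), $(\ell,G*\ell)\le CT^{3/2}+2\int_0^{|\omega|}I_t\,dt$. So for large $C_1$, a bad path has $\int I_t\,dt\ge T^{5/3}/4$. Jensen's inequality then gives $\int I_t^{18}\,dt\ge cT^{13}$.

Expand $I_t^{18}$ as an integral over $18$ ordered times, and split the path at these times and at $t$. Integrate the pieces from last to first, using (W1) and $G_{1/T+V}\le G_{1/T}\le G$ for $V\ge0$. This gives
$$\mathsf R'\Big[\int_0^{|\omega|}I_t^{18}\,dt\Big]\le18!\;\chi(\mu+1/T)^2\,\|G*f\|_\infty^{18}\le CT^{4+9}.$$
Hence bad paths also contribute at most $C$, and (5.9) follows.

Now choose $C_1\ge2C_2$. By (5.9), some $t\le2T$ has $\mathcal N(t)\le\frac12$. By (5.2),
$$\frac mh\le2\int_0^{2T}\mathcal N\le CT^2\le Cm^{-280}.\qquad∎$$

**Proof of Theorem 1(c).** The GHS inequality gives $-\partial_\mu M\le M\,\partial_hM$. Hence $y(t)=M(\mu+t,h+tm)$ satisfies $y'\ge(m-y)\,\partial_hM$. So $y(0)\ge m$ implies $y(t)\ge m$ for all $t\ge0$.

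Take $t=(\mu_c-\mu)_++h$, so that $\mu+t>\mu_c$. By Proposition 5, for each $m\le1$, eventually
$$M(\mu,h)\ge m\quad\Longrightarrow\quad2h+(\mu_c-\mu)_+\ge cm^{281}.$$
Choose $m=C\big(h+(\mu_c-\mu)_+\big)^{1/281}$ with $C$ large. The conclusion then fails, so eventually $M(\mu,h)<m$. ∎

## 6. An entropy bound from space-time localisation

### 6.1 The Moinat–Weber estimate

In this section $z=(t,x)$, $\mathcal L=\partial_t-\Delta$, and $P=(0,1)\times(-1,1)^3$. Distances $d$ and Hölder spaces $C^a$ are parabolic. Absorbing $\mu$ into the renormalisation constants, we write the mollified equation as
$$\mathcal Lu=-u^3+(3\mathsf c_1-9\mathsf c_2)u+\zeta,\qquad\zeta=\sqrt2\,\xi_\delta.\tag{6.1}$$

An *enhancement* of $\zeta$ on a set is a triple $\mathbf Z=(Z,Y_2,Y_3)$ of smooth functions on $\mathbb R^4$ that satisfy $\mathcal LZ=\zeta$ and $\mathcal LY_i=Z_i$ on that set. Here
$$Z_2=Z^2-\mathsf c_1,\qquad Z_3=Z^3-3\mathsf c_1Z .$$
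Write $Y^z=Y-Y(z)$, and assign the degrees $|Y_2|=1$ and $|Y_3|=\frac12$. We use the following six functions $\Pi_z\tau$, with degrees $|\tau|$.

| $\Pi_z\tau$ | $Z$ | $Z_2$ | $Z_3$ | $Y_2^zZ_2-\mathsf c_2$ | $Y_3^zZ$ | $Y_3^zZ_2-3\mathsf c_2Z$ |
|---|---|---|---|---|---|---|
| degree | $-\frac12$ | $-1$ | $-\frac32$ | $0$ | $0$ | $-\frac12$ |

Fix a small $\kappa\le\frac1{16}$. Let $\varphi_z^\lambda$ denote the parabolic, mass-preserving rescaling to scale $\lambda$ about $z$ of a test function supported in the unit ball with $C^2$ norm at most $1$. Let $\|\mathbf Z\|_R$ be the least $A\ge1$ such that
$$|(\Pi_z\tau,\varphi_z^\lambda)|\le A\lambda^{|\tau|-\kappa},\qquad|Y_i^z(z')|\le A\,d(z,z')^{|Y_i|-\kappa}$$
for all $z\in[-R,R]^4$, $\lambda\le1$ and $d(z,z')\le1$.

This norm controls all the norms in [MW, Theorem 2.1]. That theorem therefore gives the following.

**(MW)** If $\zeta$ is any smooth function, $u$ solves (6.1) on $P$, and $\mathbf Z$ enhances $\zeta$ on $P$, then
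$$|u-Z|\le C\|\mathbf Z\|_3^3\qquad\text{on }\{1\}\times[-\tfrac12,\tfrac12]^3 .$$

For mollified white noise there are enhancements $\mathbf Z^\delta$ on $[-10,10]^4$ that depend only on the noise in a fixed bounded box. Their norms $\|\mathbf Z^\delta\|_{10}$ converge in every $L^p$ as $\delta\to0$; see [H, §10] and [MW, Remark 2.2].

### 6.2 A short impulse barely changes the enhancement

**Lemma 6.** Let $\mathbf Z$ enhance $\zeta$ on $[-10,10]^4$. Let $N\ge2\|\mathbf Z\|_{10}$ and $r=N^{-16}$. Suppose that $g$ is smooth, is supported in $\{|t-1|\le r^2,\ |x|_\infty\le4\}$, and satisfies $|\partial_t^a\partial_x^bg|\le C_{a,b}Nr^{-2a}$.

Then $\zeta+\mathcal Lg$ has an enhancement $\tilde{\mathbf Z}$ on $P$ with
$$\tilde Z=Z+g,\qquad\|\tilde{\mathbf Z}\|_3\le\|\mathbf Z\|_{10}+C .$$

*Proof.* A hat denotes a new quantity minus the old one. Thus
$$\hat Z=g,\qquad\hat Z_2=2gZ+g^2,\qquad\hat Z_3=3gZ_2+3g^2Z+g^3 .$$
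Let $\vartheta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
$$\hat Y_i=\vartheta\big((t-1)/r^2\big)\,\mathcal L^{-1}\hat Z_i ,$$
where $\mathcal L^{-1}$ is convolution with the heat kernel. This gives an enhancement on $P$. The functions $\hat Z,\hat Z_i,\hat Y_i$ are supported in the strip $|t-1|\le2r^2$.

*Scales $\lambda\le r$.* Dilate space-time by $1/r$ about $(1,0)$, and multiply each function of degree $a$ by $r^{-a}$. This preserves the definitions, with $\mathsf c_1$ replaced by $r\mathsf c_1$. The norm of $\mathbf Z$ becomes at most $Nr^{-\kappa}\le N^2$. The function $g$ and its derivatives become $O(Nr^{1/2})=O(N^{-7})$.

In these variables, multiplication by smooth functions and Schauder estimates give
$$\|\hat Z_2\|_{C^{-1/2-\kappa}}+\|\hat Z_3\|_{C^{-1-\kappa}}+\|\hat Y_2\|_{C^{3/2-\kappa}}+\|\hat Y_3\|_{C^{1-\kappa}}\le CN^{-5}.$$
Furthermore,
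$$\mathcal L\big(\mathcal L^{-1}\hat Z_3-3gY_2^z\big)=3g^2Z+g^3-3(\mathcal Lg)Y_2^z+6\nabla g\cdot\nabla Y_2 .$$
By the interior Schauder estimate, $R_z=\hat Y_3-3gY_2^z$ has $C^{3/2-\kappa}$ norm at most $CN^{-5}$ within distance $2$ of $z$.

The changes in the three products are
$$Y_2^z\hat Z_2+\hat Y_2^z\tilde Z_2,\qquad\qquad Y_3^zg+\hat Y_3^z\tilde Z,$$
$$2g\,Y_3^zZ+g^2Y_3^z+3g\,(Y_2^zZ_2-\mathsf c_2)+\hat Y_3^z\hat Z_2+\big(R_z-R_z(z)\big)Z_2 .$$
Each term with an explicit factor $g$ is a smooth function times a quantity controlled by the norm of $\mathbf Z$. Every other term is covered by Young's product estimate
$$|(H^zU,\varphi^\lambda_z)|\le C\lambda^{\min(a,1)-b}\,\|H\|_{C^a}\|U\|_{C^{-b}},\qquad0<b<a<2,\ a\ne1 .$$

Returning to the original variables, we obtain for $\lambda\le r$
$$|(\hat\Pi_z\tau,\varphi_z^\lambda)|\le CN^{-3}\lambda^{|\tau|}(r/\lambda)^\kappa,\qquad|\hat Y_i|\le CN^{-3}r^{|Y_i|}.\tag{6.2}$$
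We also obtain the required bound on increments of $\hat Y_i$ at distances up to $r$. At larger distances that bound follows from (6.2).

*Scales $r<\lambda\le1$.* On the strip, a partition of unity writes $\varphi_z^\lambda$ as a sum of $O((\lambda/r)^3)$ terms. Each term is $O((r/\lambda)^5)$ times a test function at scale $r$, centred at some $z'$ with $d(z,z')\le\lambda$. So for functions supported in the strip, a bound at scale $r$ gains a factor $(r/\lambda)^2$ at scale $\lambda$. All degrees exceed $-2+\kappa$, so this handles $\hat Z,\hat Z_2,\hat Z_3$.

For a product $\tau=YU$, with $U\in\{Z,Z_2\}$, we have
$$\hat\Pi_z\tau+\hat Y(z)U=\hat\Pi_{z'}\tau+\tilde Y^z(z')\,\hat U+\hat Y(z')\,U .$$
The left side is supported in the strip. By (6.2), its pairing with $\varphi^\lambda_z$ is at most
$$C(r/\lambda)^2N^{-2}\big(r^{|\tau|-\kappa}+\lambda^{|Y|-\kappa}r^{|U|}\big)\le C\lambda^{|\tau|-\kappa}.$$
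Finally, $\hat Y(z)U$ contributes at most $CN^{-2}r^{|Y|}\lambda^{|U|-\kappa}\le C\lambda^{|\tau|-\kappa}$. ∎

### 6.3 Envelopes of bounded entropy per unit volume

**Proposition 7.** Fix $\mu\in\mathbb R$. There are $t_0$ and $C$ such that, for all large $L$, there are processes $w^\pm$ on the torus with the following properties.

(i) Every solution $u$ started at time $-1$ satisfies $w^-_t\le u_t\le w^+_t$ for $t\ge t_0$, almost surely, in the sense of distributions.

(ii) After time $t_0$, each of $w^\pm$ is Markov with semigroup $P^L_t$. Their joint law is invariant under translations by $\mathbb Z^3$.

(iii) The law of $w^\pm_{t_0}$ has relative entropy at most $CL^3$ with respect to $\nu^L$. That is,
$$\mathbb E\,\Psi(w^\pm_{t_0})\le\log\nu^L(e^\Psi)+CL^3\qquad\text{for all measurable }\Psi.$$

*Proof.* For $j\in(\mathbb Z/L\mathbb Z)^3$, let $\mathbf Z^\delta_j$ be the enhancement of the noise translated by $j$. Choose a sequence $\delta_n\to0$ so fast that
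$$A_j=\sup_n\|\mathbf Z_j^{\delta_n}\|_{10}$$
has all moments. For large $L$, the law of $A_j$ depends on neither $j$ nor $L$. Put $N_j=\lceil C_*A_j^3\rceil$, with $C_*$ to be chosen. These integers depend only on the noise before some fixed time $t_0>1$.

Choose smooth nonnegative functions $\bar g$ and $\psi$ as follows.

- $\bar g$ is supported in $[-\frac12,\frac12]$, equals $1$ on $[-\frac14,\frac14]$, and is nondecreasing on $(-\infty,0]$.
- $\psi$ is supported in $[-3,3]^3$ and equals $1$ on $[-2,2]^3$.

For a family $\mathbf n=(n_j)$ of positive integers, set
$$g_n(t,x)=n\,\bar g\big(n^{32}(t-1)\big)\psi(x),\qquad k_{\mathbf n}=\mathbf 1_{t\le1}\sum_j\partial_tg_{n_j}(t,x-j).$$
Then $k_{\mathbf n}$ is smooth and nonnegative, and $\|k_{\mathbf n}\|_{L^2}^2\le C\sum_jn_j^{34}$.

Let $w^{\pm,\mathbf n}$ solve (1.1) with the extra forcing $\pm k_{\mathbf n}$, starting at time $-1$ from an independent sample of $\nu^L$. These countably many solutions are well defined by the Cameron–Martin theorem. Put $w^\pm=w^{\pm,\mathbf N}$, where $\mathbf N=(N_j)$. Property (ii) is immediate.

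For (i), work first with mollification $\delta_n$. The forcing is then mollified as well. For $n$ large, the mollified $g_{N_j}$ satisfies the hypotheses of Lemma 6. It is also independent of $x$ on $P$, and equals $N_j$ on the top face of $P$.

By the classical comparison principle, $w^+$ lies above the solution $w_j$ that has the same initial condition and only the $j$-th term of the forcing. After translating by $j$, that term equals $\mathcal Lg_{N_j}$ on $P$. Apply Lemma 6, and apply (MW) to both $w_j$ and $u$. At time $1$, on the unit cube centred at $j$,
$$w^+\ge w_j\ge Z_j+N_j-CA_j^3\ge Z_j+CA_j^3\ge u,$$
provided $C_*$ is large. Here $Z_j$ is the first component of the $j$-th enhancement.

These cubes cover the torus. So $w^+\ge u$ at time $1$, and by comparison at all later times. The argument for $w^-$ is the same with $-g$. Letting $\delta_n\to0$ along a subsequence on which all these solutions converge almost surely proves (i).

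For (iii), the Cameron–Martin formula and Cauchy–Schwarz give, for each deterministic $\mathbf n$,
$$\mathbb E\exp\big(\tfrac12\Psi(w_{t_0}^{\pm,\mathbf n})\big)\le\nu^L(e^\Psi)^{1/2}\exp\big(\tfrac14\|k_{\mathbf n}\|_{L^2}^2\big).$$
Since $\sum_{n\ge1}e^{-n}<1$, summing over the possible values of $\mathbf N$ yields
$$\mathbb E\exp\Big(\tfrac12\Psi(w^\pm_{t_0})-\tfrac14\|k_{\mathbf N}\|_{L^2}^2-\sum_jN_j\Big)\le\nu^L(e^\Psi)^{1/2}.$$
Jensen's inequality and $\mathbb EN_j^{34}\le C$ give (iii). ∎

## 7. The dynamics

### 7.1 Relaxation of the magnetisation

**Lemma 8.** (a) If $\mu>\mu_c$, there are $\gamma,C>0$ such that, for all large $L$, all $t\ge0$ and all $\theta$,
$$\log\nu^L\big(e^{\theta P^L_tX}\big)\le C\theta^2e^{-2\gamma t}L^3 .$$

(b) If $\mu=\mu_c$, then for every $a_0>0$ there is $\theta>0$ such that, for all large $L$ and all $T>0$,
$$\log\nu^L\Big(\exp\Big(\theta\int_0^TP_t^LX\,dt\Big)\Big)\le a_0\theta TL^3 .$$

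*Proof.* It suffices to prove both bounds eventually on the lattice. Indeed, both concern $\mathbb E\exp\mathbb E[\Xi\mid u_0]$ for the stationary process, where $\Xi$ is linear in $(X(u_t))_t$. This quantity is the supremum of
$$\mathbb E\big[e^{H(u_0)}\big(1+\Xi-H(u_0)\big)\big]$$
over bounded continuous $H$. These expectations converge as $\varepsilon\to0$, by (S1) and uniform integrability. We write $\nu$ and $P_t$ for the lattice measure and semigroup during this proof.

(a) Let $q=1+e^{2\gamma t}$. By Jensen's inequality, the hypercontractivity implied by (C6), and (C2),
$$\nu(e^{\theta P_tX})\le\nu\big((P_te^{\theta X/q})^q\big)\le\nu(e^{2\theta X/q})^{q/2}\le e^{\theta^2\chi L^3/q}.$$

(b) The generator plus $\theta X$ is unitarily equivalent to minus a Schrödinger operator with a confining potential. It therefore has a simple top eigenvalue $e_\theta$, with a positive eigenfunction $\psi$ normalised by $\nu(\psi^2)=1$. By Jensen's inequality and the Feynman–Kac formula, the left side of (b) is at most $Te_\theta$.

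Put $\rho=\psi^2\nu$, and define $a$ by $\rho(X)=aL^3$. Testing against the constant function shows that $e_\theta\ge0$. Thus
$$0\le e_\theta=\theta aL^3-\nu\big(\|\delta\psi/\delta\phi\|_2^2\big).\tag{7.1}$$
It remains to make $a$ small.

The function $\psi$ is the limit as $T\to\infty$, after normalisation, of $\phi\mapsto\mathbb E_\phi\exp\big(\theta\int_0^TX(u_t)\,dt\big)$. The dynamics preserves order, so $\psi$ is increasing. By FKG, $\rho$ stochastically dominates $\nu$.

We now perform one step of stochastic localisation, in the sense of [E]. Fix $s>0$. Let $\nu_g$ be the measure with parameter $\mu_c+s$ and field $g$. Let $\chi_s$ and $\gamma_s$ be the susceptibility and the log-Sobolev constant at $\mu_c+s$.

Put $Y=s\phi+\sqrt s\,\zeta$, where $\zeta$ is an independent white noise on $\Lambda$. If $\phi\sim\nu$, then the conditional law of $\phi$ given $Y$ is $\nu_Y$. For $\beta>0$, the entropy inequality, (C6) and (C2) give
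$$\nu_Y(\psi^2X)-\nu_Y(\psi^2)\nu_Y(X)\le\frac2{\beta\gamma_s}\nu_Y\big(\|\delta\psi/\delta\phi\|_2^2\big)+\frac\beta2\chi_sL^3\,\nu_Y(\psi^2).$$
Take $\beta=4\theta/\gamma_s$, average over $Y$, and use (7.1):
$$\tfrac12aL^3\le2\theta\chi_sL^3/\gamma_s+\mathbb E_{\phi\sim\rho}[\nu_Y(X)].\tag{7.2}$$

Couple $\phi\sim\rho$ and $\phi'\sim\nu$ so that $\phi\ge\phi'$, and put $Y'=s\phi'+\sqrt s\,\zeta$. Then $\mathbb E\,\nu_{Y'}(X)=0$. By (C2),
$$\nu_Y(X)-\nu_{Y'}(X)\le2\nu_H(X),\qquad H=s(\phi-\phi')/2\ge0 .$$
Let $M_s=M(\mu_c+s,s)$. By GHS, the magnetisation is concave along nonnegative changes of the field. Hence
$$\nu_H(X)\le\nu_{s+H}(X)\le M_sL^3+\frac{M_s}s\int H .$$
Since $\mathbb E\int H=saL^3/2$, the last term of (7.2) is at most $M_s(2+a)L^3$. If $M_s\le\frac14$, we conclude that
$$a\le8\theta\chi_s/\gamma_s+8M_s .$$

By Proposition 5, for small $s$ we eventually have $M_s\le Cs^{1/281}$. Choose $s$ small, and then $\theta$ small, to get $a\le a_0$. ∎

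### 7.2 Proof of Theorem 2(a)

For solutions on the torus, put
$$d_L(t)=\sup_{\phi,\phi'}\mathbb E\,\big|u^\phi_t(f)-u_t^{\phi'}(f)\big| .$$
By the flow property, $d_L$ is nonincreasing.

By Proposition 7(i) and (ii), $w^+_t-w^-_t$ is a nonnegative measure for $t\ge t_0$, and its mean is $\mathbb Z^3$-periodic. It dominates the absolute difference of any two solutions. With $t_1=t_0+1$, we therefore have
$$d_L(t_1+t)\le C_fL^{-3}\,\mathbb E\big[P_t^LX(w^+_{t_0})-P^L_tX(w^-_{t_0})\big].$$

If $\mu>\mu_c$, apply Proposition 7(iii) with $\Psi=\pm e^{\gamma t}P_t^LX$. Lemma 8(a) gives
$$d_L(t_1+t)\le C_fe^{-\gamma t}.$$

If $\mu=\mu_c$, take instead $\Psi=\pm\theta\int_0^TP_t^LX\,dt$. Lemma 8(b) and the symmetry $\phi\mapsto-\phi$ give
$$d_L(t_1+T)\le\frac1T\int_0^Td_L(t_1+t)\,dt\le C_f\Big(a_0+\frac C{\theta T}\Big).$$

Both bounds are uniform in large $L$. They pass to $\mathbb R^3$ by (S2) and Fatou's lemma. In the critical case, let $T\to\infty$ and then $a_0\to0$. This proves (a).

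An invariant measure exists by (S2). Starting two solutions from two invariant measures, (a) shows that their characteristic functionals agree. So the invariant measure is unique. ∎

### 7.3 Proof of Theorem 2(b)

Let $\mu<\mu_c$. By (3.4), there is a sequence of $L$ along which $\chi^L\ge b^2L^3$, where $b=c(\mu_c-\mu)^{1/2}$. Put $\bar X=X/L^3$, and let $\rho_L$ be the probability measure proportional to $e^{L\bar X}\nu^L$. By (3.5),
$$\rho_L(\bar X<b/2)\le2e^{-Lb/2}.$$

On the lattice, the analogue of $\rho_L$ is invariant for the dynamics with the extra constant drift $L^{-2}$. By Girsanov's theorem, removing this drift on $[0,t]$ costs relative entropy $t/(4L)$. Pinsker's inequality, (S1) and the lower semicontinuity of total variation give
$$\|\rho_LP_t^L-\rho_L\|_{TV}\le C\sqrt{t/L}.\tag{7.3}$$

The measures $\pi_L=\rho_LP^L_1$ are translation invariant. By (S2), they are tight in $E$ and have bounded moments. In particular $\pi_L(\bar X^2)\le C$, so the two displayed estimates give $\liminf_L\pi_L(\bar X)\ge b/2$.

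Let $\pi$ be a limit point. By (7.3) and (S2), $\pi P_t=\pi$ for all $t$. The measure $\pi$ is translation invariant and has mean $m\ge b/2$. Its image under $\phi\mapsto-\phi$ is a second invariant measure, with mean $-m$. ∎

### 7.4 Proof of Corollary 3

By (S2), the measures $\nu^L$ are tight and all their limit points are invariant. Uniqueness gives convergence, and covariance of the semigroup gives Euclidean invariance. Reflection positivity and FKG are inherited from the lattice.

By (3.6) and Theorem 1(c), $\chi^L/L^3\to0$. So by (C3), the spectral measure of the covariance of $\nu$ is dominated by that of $(-\Delta)^{-1}$. The exponential moment bound then follows from (C2).

The spectral measure is absolutely continuous. By the Riemann–Lebesgue lemma, covariances of smeared fields therefore tend to zero at large separation. Finally, for smooth $\bar f\ge|f|$ and $\bar g\ge|g|$, FKG gives
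$$\big|\operatorname{Cov}(e^{i\phi(f)},e^{i\phi(g)})\big|\le4\operatorname{Cov}\big(\phi(\bar f),\phi(\bar g)\big).$$
Hence $\nu$ is mixing. ∎
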